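\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\Ss}{\operatorname{SS}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\bra}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Contact sets of C$^1$ hypersurfaces\\ with small spherical image}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Pogorelov's theorem on developable C$^1$ surfaces, in a weak form, to all dimensions and all ranks. If the gradient of a C$^1$ function of $n$ variables has a range of zero $(k+1)$-dimensional measure, then the contact set of each tangent hyperplane has the convex hull property in every $(k+1)$-plane. Hence it has positive $(n-k)$-dimensional measure, and it is flat wherever it is a graph over an $(n-k)$-plane. We also show that Korobkov's Sard-type theorem for gradients fails for $n\ge3$.
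\end{abstract}

\section{Introduction}

Let $u$ be a C$^1$ function on an open subset $\Omega$ of $\R^n$, let $1\le k<n$, and assume
\begin{equation}\label{eq:hyp}
\Hm^{k+1}(\nabla u(\Omega))=0,
\end{equation}
where $\Hm^d$ is the Hausdorff measure. If $u$ is C$^2$, its Hessian has rank at most $k$, and by Chern--Lashof \cite{CL} and Hartman--Nirenberg \cite{HN} each tangent hyperplane touches the graph along an $(n-k)$-dimensional disc. Condition \eqref{eq:hyp} involves no second derivative, and one may ask what it implies by itself.

For $n=2$, Pogorelov \cite[Chapter IX]{P} proved that the graph is still developable. Korobkov \cite{Ko1} showed that it suffices for $\nabla u(\Omega)$ to have no interior point, and that this range is then a null set. He also treated one-dimensional ranges in any dimension \cite{Ko2}. For $k\ge2$, the published results known to us assume second derivatives, at least in a generalized sense; see Jerrard \cite{J} and Jerrard--Pakzad \cite{JP}.

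Here we assume nothing beyond C$^1$. The {\em contact set} of an affine function $a$ is
$$L_a=\{x\in\Omega\,;\ u(x)=a(x),\ \nabla u(x)=\nabla a\}.$$

\begin{theorem}\label{th:main}
Assume \eqref{eq:hyp} and let $a$ be any affine function.
\begin{itemize}
\item[{\rm (i)}] If $D\subset\Omega$ is a compact subset of an affine $(k+1)$-plane and $\partial D$ is its boundary in that plane, then $L_a\cap D\subset\conv(L_a\cap\partial D)$.
\item[{\rm (ii)}] Every non-empty relatively open subset of $L_a$ has positive $\Hm^{n-k}$-measure.
\end{itemize}
Moreover, let $V\subset\R^n$ be a linear subspace of dimension $k$.
\begin{itemize}
\item[{\rm (iii)}] If, in a neighborhood of $x\in L_a$, each translate of $V$ contains at most one point of $L_a$, then $L_a$ coincides near $x$ with an affine $(n-k)$-plane.
\item[{\rm (iv)}] Either $L_a$ contains a flat $(n-k)$-dimensional disc, or its intersection with almost every translate of $V$ has no isolated point.
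\end{itemize}
\end{theorem}

This falls short of full developability. We do not exclude the second alternative of (iv), in which a contact set branches at all scales. Whether \eqref{eq:hyp} alone forces a flat disc through each point is therefore left open for $k\ge2$.

The question of extending Korobkov's Sard-type theorem has a complete answer, which is negative.

\begin{theorem}\label{th:sard}
For every $n\ge3$ there is a {\rm C}$^1$ function on a half-space of $\R^n$ whose gradient range has positive Lebesgue measure and no interior point.
\end{theorem}

Theorem \ref{th:main} is a special case of a statement on microsupports of arbitrary sheaves. We apply the Legendre transform at the level of sheaves, and use an argument of Kashiwara, Monteiro Fernandes and Schapira \cite{KMS2} to pass from a sheaf to a closed set. For a closed set, the result follows from Rademacher's theorem.

\section{Notations and background}\label{S:review}

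Let $\A$ be the space of affine functions on $\R^n$. We write $a=(\xi,s)$ when $a(x)=\bra{x,\xi}+s$, and $|a|^2=|\xi|^2+s^2$. We set $J=\R^n\times\A$. The orthogonal projection onto a linear subspace $E\subset\R^n$ is denoted by $\pr_E$.

A point $y$ of a subset $L$ of a Euclidean space is called a {\em peak point} if the restriction to $L$ of some linear function has a strict local maximum at $y$. We shall use the following fact.
\begin{equation}\label{eq:peak}
\parbox{0.82\textwidth}{If $C$ is compact and an affine function $\ell$ is positive somewhere on $C$, then $C$ has a peak point at which $\ell>0$.}
\end{equation}
Indeed, take a point of $C$ farthest from $-R\,\nabla\ell$, with $R$ large.

Our reference for sheaves is \cite{KS}. We fix a field $\kk$. For a real analytic manifold $Y$ and $G\in D^b(\kk_Y)$, the microsupport $\Ss(G)$ is a closed conic subset of $T^*Y$. For $j\in\Z$, the truncated microsupport $\Ss_j(G)$ is the closure of the set of covectors $(y;d\varphi(y))$, where $\varphi$ is a C$^\infty$ function vanishing at $y$ such that $H^i_{\{\varphi\ge0\}}(G)_y\ne0$ for some $i\le j$. These sets increase with $j$. They are empty for $j\ll0$ and equal to $\Ss(G)$ for $j\gg0$. By \cite{KMS1} (see also \cite[\S2]{KMS2}),
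\begin{equation}\label{eq:trunc}
\parbox{0.82\textwidth}{$p\notin\Ss_j(G)$ if and only if $G$ is isomorphic in $D^b(\kk_Y;p)$ to an object with no cohomology in degrees $\le j$.}
\end{equation}
Here $D^b(\kk_Y;p)$ is the quotient of $D^b(\kk_Y)$ by the objects whose microsupport avoids $p$.

We identify $J$ with an open set of rays in each of two cotangent bundles. To $(x,a)$, with $a=(\xi,s)$, correspond the rays of
$$(x,a(x);-\xi,1)\in T^*(\R^n\times\R)\qquad\mbox{and}\qquad(\xi,s;x,1)\in T^*\A .$$
If $F$ is an object of the bounded derived category on an open subset of $\R^n\times\R$ or of $\A$, we denote by $\Lambda(F)$ and $\Lambda_j(F)$ the locally closed subsets of $J$ defined by $\Ss(F)$ and $\Ss_j(F)$. For a C$^1$ function $u$, \cite[Proposition 5.3.3]{KS} gives
\begin{equation}\label{eq:epi}
\Lambda(\kk_{\{t\ge u(x)\}})=\{(x,a)\,;\ x\in L_a\}.
\end{equation}

With $t=a(x)$ one has $dt-\bra{\xi,dx}=ds+\bra{x,d\xi}$. Hence the two identifications differ by a contact transformation, the Legendre transform. By \cite[Theorem 7.2.1 and Corollary 7.2.2]{KS}, a contact transformation is locally induced by an equivalence of microlocal categories which transports microsupports. In particular:
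\begin{equation}\label{eq:qct}
\parbox{0.82\textwidth}{for $F$ on an open subset of $\R^n\times\R$ and $p\in\Lambda(F)$, there are an open set $Y\subset\A$ and $G\in D^b(\kk_Y)$ such that $\Lambda(G)=\Lambda(F)$ in a neighborhood of $p$.}
\end{equation}

\section{Normals to sets of affine functions}

The next definition expresses the notion of normal vector of Bony \cite{B} in the chart $J$.

\begin{definition}
Let $S$ be a locally closed subset of $\A$. We denote by $N(S)$ the set of $(x,a)\in J$ such that $a\in S$ and, for some constant $C$,
$$b(x)\ge a(x)-C|b-a|^2\quad\mbox{for all $b\in S$ close to $a$.}$$
\end{definition}

Equivalently, some C$^\infty$ function, whose differential at $a$ is a positive multiple of $(x,1)$, has a local minimum on $S$ at $a$.

\begin{proposition}\label{pro:set}
Let $S\subset\A$ be locally closed, let $(x_0,a_0)\in N(S)$, and let $E\ne0$ be a linear subspace of $\R^n$. Let $D$ be a closed ball of $x_0+E$ having $x_0$ in its relative interior. Assume that there is a closed Lebesgue null subset $Z$ of $E$ such that $\pr_E\nabla a\in Z$ for all $(x,a)\in N(S)$ in a neighborhood of $D\times\{a_0\}$. Then $x_0$ belongs to the convex hull of the compact set
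$$A=\{x\in\partial D\,;\ (x,a_0)\in\overline{N(S)}\}.$$
\end{proposition}

\begin{proof}
After translations, $x_0=0$ and $a_0=0$. Let $c$ be the center of $D$ and $\rho>|c|$ its radius. For $\delta\ge0$ and $\zeta\in E$, set
$$h_\delta(\zeta)=\bra{c,\zeta}+\rho\sqrt{|\zeta|^2+\delta^2}\ \ge0 .$$
For $\delta>0$, the gradient of $h_\delta$ takes its values in $D$. For $\zeta\neq0$, one has $\nabla h_0(\zeta)\in\partial D$.

Since $(0,0)\in N(S)$, there are $\varepsilon,M>0$ such that $S_0=S\cap\{|a|\le\varepsilon\}$ is compact and $s+M|a|^2\ge|a|^2$ for all $a=(\xi,s)\in S_0$. For $\eta\in E$, consider the function
$$\Phi_{\eta,\delta}(a)=s+M|a|^2+h_\delta(\pr_E\xi-\eta).$$
Let $a=(\xi,s)$ minimize it on $S_0$. Comparing with the value at $0$, we get
\begin{equation}\label{eq:small}
|a|^2\le h_\delta(-\eta)\le\rho\,(2|\eta|+\delta).
\end{equation}
Take $\eta$ and $\delta$ small. Then $|a|<\varepsilon$, so that $a$ is a local minimum on $S$. If $\delta>0$ or $\pr_E\xi\ne\eta$, the function $\Phi_{\eta,\delta}$ is C$^\infty$ near $a$, and therefore
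\begin{equation}\label{eq:normal}
\Bigl(\frac{\nabla h_\delta(\pr_E\xi-\eta)+2M\xi}{1+2Ms},\ a\Bigr)\in N(S).
\end{equation}
By \eqref{eq:small}, this point is close to $D\times\{0\}$. Hence $\pr_E\xi\in Z$ whenever $\delta>0$. Letting $\delta$ tend to $0$, we obtain for each small $\eta$ a minimizer $a_\eta=(\xi_\eta,s_\eta)$ of $\Phi_{\eta,0}$ on $S_0$ with $\pr_E\xi_\eta\in Z$.

Set $\beta(\eta)=\min_{S_0}\Phi_{\eta,0}$. This is a Lipschitz function on $E$, and
\begin{equation}\label{eq:beta}
\beta\ge0=\beta(0).
\end{equation}
Almost every small $\eta$ lies outside $Z$ and is a point of differentiability of $\beta$. For such an $\eta$ one has $\pr_E\xi_\eta\ne\eta$. The function $\eta'\mapsto\Phi_{\eta',0}(a_\eta)$ is then smooth near $\eta$, bounds $\beta$ from above, and agrees with it at $\eta$. Thus
$$-\nabla\beta(\eta)=\nabla h_0(\pr_E\xi_\eta-\eta)\in\partial D .$$
By \eqref{eq:small} and \eqref{eq:normal}, all cluster values of these vectors, as $\eta\to0$, belong to $A$.

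Suppose $0\notin\conv A$, and choose $e\in E$ with $\bra{e,x}>1$ for all $x\in A$. Then $\bra{e,\nabla\beta}\le-1$ almost everywhere near $0$. As $\beta$ is Lipschitz, $\beta(\lambda e)\le-\lambda$ for small $\lambda>0$. This contradicts \eqref{eq:beta}.
\end{proof}

\begin{remark}
The set $A$ need not contain two points on opposite sides of $x_0$. Let $n=2$, let $Z$ be the Sierpi\'nski gasket, and let $S=Z\times[0,\infty)$. All the holes of $Z$ are positively homothetic triangles. Hence, if $\xi\in Z$ is interior to $\conv Z$, the fiber of $\overline{N(S)}$ over $(\xi,0)$ consists of three half-lines, and contains no segment centered at $0$. This is why our argument gives a convex hull property instead of rulings.
\end{remark}

The reduction of sheaves to closed sets uses the support of a section of the lowest cohomology sheaf. This argument is taken from the proof of \cite[Theorem 4.1]{KMS2}; we give it in the form that we need.

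\begin{proposition}\label{pro:low}
Let $Y\subset\A$ be open, let $G\in D^b(\kk_Y)$, and let $U\subset\R^n\times Y$ be an open set meeting $\Lambda(G)$. There is a non-empty set $\Sigma\subset\Lambda(G)\cap U$, closed in $U$, with the following property. Each $p\in\Sigma$ has an open neighborhood $U_p\subset U$ such that, for every neighborhood $U'$ of $p$, some locally closed set $S\subset\A$ satisfies
$$N(S)\cap U'\ne\emptyset,\qquad N(S)\cap U_p\subset\Sigma .$$
\end{proposition}

\begin{proof}
Let $j$ be the smallest integer such that $\Lambda_j(G)$ meets $U$, and set $\Sigma=\Lambda_j(G)\cap U$. Let $p\in\Sigma$. Since $p\notin\Lambda_{j-1}(G)$, by \eqref{eq:trunc} the object $G$ is isomorphic at $p$ to some $G'$ with no cohomology in degrees $<j$. Such an isomorphism persists on an open neighborhood $U_p\subset U$ of $p$. Applying \eqref{eq:trunc} again, we get $\Lambda_j(G')\cap U_p=\Sigma\cap U_p$.

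For any C$^\infty$ function $\varphi$ vanishing at $a$, the group $H^i_{\{\varphi\ge0\}}(G')_a$ is zero for $i<j$, and
\begin{equation}\label{eq:lowest}
H^j_{\{\varphi\ge0\}}(G')_a\simeq\Gamma_{\{\varphi\ge0\}}(H^j(G'))_a .
\end{equation}
As $p\in\Lambda_j(G')$, there are $a$ and $\varphi$ such that the ray of $(a;d\varphi(a))$ lies in $U'$ and \eqref{eq:lowest} is not zero. Represent a non-zero element by a section $\sigma$ of $H^j(G')$, defined on an open neighborhood of $a$ and supported by $\{\varphi\ge0\}$. Its support $S$ is locally closed, contains $a$, and $\varphi|_S$ is minimal at $a$. Hence $N(S)$ meets $U'$.

Now let $(x,b)\in N(S)$. There is a C$^\infty$ function $\psi$ with $\psi(b)=0$, $d\psi(b)=(x,1)$, and $\psi\ge0$ on $S$ near $b$. The germ of $\sigma$ at $b$ is a non-zero element of $\Gamma_{\{\psi\ge0\}}(H^j(G'))_b$. Thus $N(S)\subset\Lambda_j(G')$.
\end{proof}

\section{Convex hull property of contact sets}

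\begin{theorem}\label{th:sheaf}
Let $X$ be an open subset of $\R^n\times\R$, let $F\in D^b(\kk_X)$, and let $E\ne0$ be a linear subspace of $\R^n$. Assume that
$$\{\pr_E\nabla a\,;\ (x,a)\in\Lambda(F)\}$$
is a Lebesgue null subset of $E$. Then, for all $a\in\A$ and $z\in E^\perp$, the set $\{y\in E\,;\ (y+z,a)\in\Lambda(F)\}$ has no peak point.
\end{theorem}

\begin{proof}
Write $J=E\times W$ with $W=E^\perp\times\A$. For $\Sigma\subset J$ and $w\in W$, let $\Sigma_w\subset E$ be the fiber over $w$. We shall use twice the following consequence of the compactness of spheres.
\begin{equation}\label{eq:cap}
\parbox{0.82\textwidth}{Let $\Sigma$ be closed in an open set $U\subset J$, and let $y$ be a peak point of $\Sigma_w$. There are a closed ball $D\subset E$ centered at $y$, an open neighborhood $W'$ of $w$ and an affine function $\ell$ on $E$, such that $D\times W'\subset U$, $\ell(y)>0$, and $\ell<0$ on $\Sigma_{w'}\cap\partial D$ for all $w'\in W'$.}
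\end{equation}

Suppose that $y_0$ is a peak point of $\Lambda(F)_{w_0}$. By \eqref{eq:qct}, there are $G\in D^b(\kk_Y)$ and an open neighborhood $U_0\subset\R^n\times Y$ of $(y_0,w_0)$ such that $\Lambda:=\Lambda(F)\cap U_0$ is equal to $\Lambda(G)\cap U_0$. This set is closed in $U_0$. Let $D_0,W_0,\ell_0$ be given by \eqref{eq:cap} for $\Lambda$ at $(y_0,w_0)$, and put
$$U=(\Int D_0\cap\{\ell_0>0\})\times W_0 .$$
Let $\Sigma\subset\Lambda\cap U$ be given by Proposition \ref{pro:low}.

Choose $(y',w_1)\in\Sigma$ and $0<c<\ell_0(y')$. The set $\Sigma_{w_1}\cap\{\ell_0\ge c\}$ is compact, since $\Sigma$ is closed in $U$ and $\ell_0<0$ on $\Lambda_{w_1}\cap\partial D_0$. By \eqref{eq:peak}, it has a peak point $y_1$ with $\ell_0(y_1)>c$. Then $y_1$ is a peak point of $\Sigma_{w_1}$.

Set $p=(y_1,w_1)$, and let $D_1,W_1,\ell_1$ be given by \eqref{eq:cap} for $\Sigma\cap U_p$ at $p$. Proposition \ref{pro:low} provides a locally closed set $S$ with $N(S)\cap U_p\subset\Sigma$, and a point
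$$(y_2,w_2)\in N(S),\qquad y_2\in\Int D_1,\quad \ell_1(y_2)>0,\quad w_2\in W_1 .$$
Let $C\subset U_p$ be a compact neighborhood of $D_1\times\{w_2\}$. The image $Z$ of $\Sigma\cap C$ by $(x,a)\mapsto\pr_E\nabla a$ is compact, and it is null by hypothesis. Hence Proposition \ref{pro:set} applies. Since $\overline{N(S)}\cap U_p\subset\Sigma$, it gives
$$y_2\in\conv(\Sigma_{w_2}\cap\partial D_1).$$
This is impossible, because $\ell_1$ is negative on the right-hand side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} {\rm (i)}]
Let $E'$ be the affine plane containing $D$, and $E$ its direction. By \eqref{eq:hyp}, the set $\pr_E\nabla u(\Omega)$ is null in $E$. By \eqref{eq:epi} and Theorem \ref{th:sheaf}, $L_a\cap E'$ has no peak point.

If the inclusion failed, some affine function would be negative on $L_a\cap\partial D$ and positive somewhere on $L_a\cap D$. By \eqref{eq:peak}, $L_a\cap D$ would have a peak point outside $\partial D$. This would be a peak point of $L_a\cap E'$.
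\end{proof}

From now on, $V$ is a $k$-dimensional linear subspace, and we write $x=(y,z)\in V\times V^\perp$. A {\em box} for $L_a$ is a product $B\times T\subset\Omega$ of a closed ball $B\subset V$ and an open ball $T\subset V^\perp$, such that $L_a$ meets $B\times T$ and does not meet $\partial B\times T$. For $z\in T$, we set $L(z)=\{y\in B\,;\ (y,z)\in L_a\}$.

\begin{corollary}\label{co:box}
Assume \eqref{eq:hyp}, and let $B\times T$ be a box for $L_a$. Then $L(z)\ne\emptyset$ for all $z\in T$. The set of $z$ for which $L(z)$ is a single point is convex, and on that set this point is an affine function of $z$.
\end{corollary}

\begin{proof}
Let $z_0\ne z_1$ be in $T$, and let $0<\lambda<1$. Theorem \ref{th:main} (i), applied to $D=B\times[z_0,z_1]$, gives
\begin{equation}\label{eq:convex}
L((1-\lambda)z_0+\lambda z_1)\subset(1-\lambda)\conv L(z_0)+\lambda\conv L(z_1).
\end{equation}
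Choose $z_*$ with $L(z_*)\neq\emptyset$. Any other $z_0\in T$ is an endpoint of a segment of $T$ having $z_*$ in its interior, so $L(z_0)\ne\emptyset$ by \eqref{eq:convex}. If $L(z_0)$ and $L(z_1)$ are single points, the right-hand side of \eqref{eq:convex} is a single point, and the inclusion is an equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} {\rm (ii)--(iv)}]
Since $L_a$ is closed in $\Omega$, a point $x=(y,z)$ which is isolated in $L_a\cap(x+V)$ is interior to arbitrarily small boxes with $L(z)=\{y\}$. We may take their centers and radii rational, in fixed coordinates on $V$ and $V^\perp$.

(ii) Suppose that $\Hm^{n-k}(L_a\cap O)=0$ for an open neighborhood $O$ of $x\in L_a$. The invariant measure of the set of $k$-dimensional subspaces passing within distance $r$ of a vector $v\neq0$ is at most a constant times $(r/|v|)^{n-k}$ (\cite[Lemma 3.11]{M}). Covering $L_a\cap O$ by small balls, we find that $L_a\cap O\cap(x+V)=\{x\}$ for almost every $V$. For such a $V$ there is a box $B\times T\subset O$. By Corollary \ref{co:box}, the projection of $L_a\cap O$ to $V^\perp$ contains $T$, which is a contradiction.

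(iii) In a small box around $x$, every $L(z)$ is a single point. Hence $L_a$ is the graph of an affine map in this box.

(iv) Suppose that the set of $z$ for which $L_a\cap(z+V)$ has an isolated point is not null. There are countably many rational boxes. For one of them, the set of $z$ for which $L(z)$ is a single point is not null. Being convex, it contains a ball, and over this ball $L_a$ contains the graph of an affine map.
\end{proof}

\section{Gradient ranges with empty interior}

We identify $\A$ with $\R^3$ when $n=2$. The following construction is of the type introduced by Whitney \cite{W}.

\begin{proposition}\label{pro:whitney}
Let $Q$ be a non-empty compact set of affine functions on $\R^2$. There are a compact set $C\subset\R^2$ and a {\rm C}$^1$ function $v$ on $\R^2$, of class {\rm C}$^\infty$ outside $C$, such that $Q$ is exactly the set of affine functions tangent to $v$ at points of $C$.
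\end{proposition}

\begin{proof}
Set $m=121$, $r_j=(3m)^{-j}$ and $\delta_j=2^{-j}\delta_0$. We construct finite families of disjoint closed squares, those of generation $j$ having side $r_j$ and edges parallel to the axes. Each square $T$, with center $c_T$, carries an affine function $a_T$. For $T$ of generation $j$, put
$$Q_T=\{a\in Q\,;\ |\nabla(a-a_T)|_\infty\le\delta_j,\ |(a-a_T)(c_T)|\le4\delta_jr_j\}.$$
Generation $0$ consists of one square, with $a_T=0$, and we take $\delta_0$ so large that $Q_T=Q$.

Let $T$ be of generation $j$. Divide it into $m^2$ cells of side $3r_{j+1}$, and order them so that consecutive cells share an edge. Since $4(30m+1)\le m^2$, we can select four disjoint runs of consecutive cells, indexed by $e\in\{\pm1\}^2$, and number each run by $i=-15m,\dots,15m$. In the cell $(e,i)$, let $T'$ be the concentric square of side $r_{j+1}$, and define $a_{T'}$ by
$$\nabla a_{T'}=\nabla a_T+\delta_{j+1}e,\qquad a_{T'}(c_{T'})=a_T(c_{T'})+i\,\delta_jr_{j+1}.$$
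The children of $T$ are those $T'$ for which $Q_{T'}\ne\emptyset$.

We claim that each $a\in Q_T$ belongs to $Q_{T'}$ for some child $T'$. Choose $e$ such that $|\nabla(a-a_T)-\delta_{j+1}e|_\infty\le\delta_{j+1}$. On $T$ one has $|a-a_T|\le5\delta_jr_j=15m\,\delta_jr_{j+1}$. Hence, along the run $e$, the number $(a-a_{T'})(c_{T'})$ is non-negative at the start and non-positive at the end. It changes by at most $4\delta_jr_{j+1}$ at each step. So its absolute value is at most $2\delta_jr_{j+1}=4\delta_{j+1}r_{j+1}$ for some $i$, which proves the claim.

For each child $T'$ of a square $T$, let $\chi_{T'}$ be a C$^\infty$ function equal to $1$ near $T'$ and supported in the interior of its cell, obtained from a fixed one by translation and scaling. Set
$$v=\sum_{T'}\chi_{T'}\,(a_{T'}-a_T).$$
The terms of generation $j+1$ have disjoint supports, on which $|a_{T'}-a_T|\le(15m+2)\delta_jr_{j+1}$. Their C$^1$ norms are therefore $O(\delta_j)$, and $v$ is C$^1$. Let $C$ be the set of points lying in a square of every generation. Outside $C$ the sum is locally finite.

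Near a square $T$ of generation $j$, the sum of the terms of generation at most $j$ equals $a_T$. Hence the tangent function at a point of $C$ is the limit of $a_T$ along the squares containing this point. It belongs to $Q$, since these squares satisfy $Q_T\ne\emptyset$. By the claim, every element of $Q$ is obtained in this way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sard}]
Apply Proposition \ref{pro:whitney} to a nowhere dense compact set $Q\subset\R^3$ of positive measure, and set $u(x,t)=t\,v(x/t)$ for $x\in\R^2$ and $t>0$. Then $\nabla u(x,t)=(\nabla a,a(0))$, where $a$ is the affine function tangent to $v$ at $x/t$. Thus the range of $\nabla u$ is the union of $Q$ and the image of $\R^2\setminus C$ by a C$^\infty$ map to $\R^3$. This image is a countable union of compact null sets. By Baire's theorem, the range has no interior point.

For $n>3$, take $u(x,t)+|z|^2$ with $z\in\R^{n-3}$.
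\end{proof}

\begin{remark}
The function $t\,v(x/t)$ has constant gradient along the rays from the origin. Taking a cube for $Q$, we see that the gradient range of a developable C$^1$ function of three variables may even have interior points.
\end{remark}

\end{document}
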